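\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}^{d}}
\newcommand{\1}{{\bf 1}}
\newcommand{\osc}{\mathop{\rm osc}}
\newcommand{\pf}{{\em Proof}.\/ }
\newcommand{\qed}{~\hfill$\Box$\medskip}
\newtheorem{theorem}{\indent\sc Theorem}
\newtheorem{lemma}{\indent\sc Lemma}
\newtheorem{corollary}{\indent\sc Corollary}

\begin{document}

\title{Invariant measures and Harnack's inequality\\ for non-local operators with measurable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for Harnack's inequality for elliptic non-local operators in non-divergence form. Their kernels are only measurable in the space variable and may be singular. The condition consists of a weak oscillation estimate and a relative Kato condition with respect to an excessive measure. For measurable perturbations of a stable L\'evy measure which dominates the isotropic one, we also determine exactly which measures are invariant.
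\end{abstract}

\footnotetext{2020 {\it MS Classification}: Primary 31C05, 47G20; Secondary 60J45, 60J76.}

\section{Main results and background}

Let $\alpha\in(0,2)$, $d\geq1$ and $\delta_y\varphi(x)=\varphi(x+y)+\varphi(x-y)-2\varphi(x)$. We study the operators
$$
L\varphi(x)=\frac12\int\delta_y\varphi(x)\,n(x,dy)\,,
$$
where $n$ is a Borel kernel such that $n(x,-A)=n(x,A)$ and
\begin{equation}\label{ell}
n(x,\{|y|>r\})\leq\Lambda_0r^{-\alpha},\qquad
\int_{|y|<r}(y\cdot e)^2\,n(x,dy)\geq\Lambda_0^{-1}r^{2-\alpha}
\end{equation}
for $x\in\R$, $r>0$ and $|e|=1$. We assume neither regularity in $x$ nor absolute continuity in $y$, and $L$ need not be self-adjoint.

A {\it process with kernel $n$} is a Hunt process $(X_t,P^x)$ on $\R$, with infinite lifetime, such that $\varphi(X_t)-\int_0^tL\varphi(X_s)ds$ is a $P^x$-martingale for all $x$ and $\varphi\in C_c^\infty(\R)$. We fix such a process; its uniqueness is not required. Harmonic functions are defined by the mean value property (Section~\ref{s:prel}). {\it Harnack's inequality} is the statement that, with one constant $C$ for all balls,
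\begin{equation}\tag{H}
u(x_1)\leq Cu(x_2)\,,\qquad x_1,x_2\in B(x,r/2)\,,
\end{equation}
whenever $u\geq0$ on $\R$ and $u$ is harmonic in $B(x,r)$. The {\it oscillation estimate} is the statement that, with one $\theta\in(0,1)$ for all balls,
\begin{equation}\tag{O}
u(x_1)-u(x_2)\leq1-\theta\,,\qquad x_1,x_2\in B(x,\theta r)\,,
\end{equation}
whenever $0\leq u\leq1$ on $\R$ and $u$ is harmonic in $B(x,r)$. Any scale invariant H\"older estimate implies (O).

Let $P_t$ be the semigroup of $X$. By an {\it excessive measure} we mean a nonzero Radon measure $m$ with $mP_t\leq m$ for $t>0$. Invariant Radon measures are examples. Given $m$ and $h\geq0$ we put
$$
[h]_{x,r}=\frac{r^\alpha}{m(B(x,r))}\int_{B(x,r)}h\,dm\,.
$$
Let $n_A(z)=n(z,A-z)$ be the rate of jumps from $z$ to $A$. The {\it relative Kato condition with respect to $m$} means that there is $K$ such that
\begin{equation}\tag{RK}
\int_0^r[n_A]_{x,s}\,\frac{ds}s\leq K\,[n_A]_{x,r}\,,\qquad x\in\R,\ r>0,\ A\subset B(x,2r)^c.
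\end{equation}

\begin{theorem}\label{t:H}
The following are equivalent.
\begin{itemize}
\item[\rm(a)] Harnack's inequality holds.
\item[\rm(b)] {\rm(O)} holds, and {\rm(RK)} holds for some excessive measure.
\item[\rm(c)] {\rm(O)} holds, and {\rm(RK)} holds for every excessive measure.
\end{itemize}
The constants depend only on each other and on $d,\alpha,\Lambda_0$. Under these conditions, for every excessive measure $m$ the Green measure of $B=B(x,r)$ satisfies
\begin{equation}\label{green}
G_B(x,dz)\leq C\Big(\int_{|z-x|}^{2r}\frac{s^{\alpha-1}\,ds}{m(B(x,s))}\Big)\,m(dz)\,.
\end{equation}
\end{theorem}

For large classes of kernels (O) is automatic. Consider the following condition of Schwab and Silvestre \cite{SS}, in which $\lambda>0$ is fixed.
\begin{itemize}
\item[(S)] For all $x$ and $r>0$ there is a set $E\subset\{r<|y|<2r\}$ such that $|E|\geq\lambda r^d$ and $n(x,dy)\geq\lambda r^{-d-\alpha}\1_E(y)\,dy$.
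\end{itemize}

\begin{corollary}\label{c:S}
If $n$ satisfies {\rm(S)}, or if $n$ does not depend on $x$, then excessive measures exist and Harnack's inequality is equivalent to {\rm(RK)}.
\end{corollary}

We next ask which measures $m$ can occur. Let $\nu$ be a symmetric L\'evy measure such that
\begin{equation}\label{nu}
\nu(rA)=r^{-\alpha}\nu(A)\,,\qquad \nu(dy)\geq|y|^{-d-\alpha}dy\,.
\end{equation}
We write $\mathcal L(\nu,\Lambda)$ for the class of operators with kernels $a(x,y)\nu(dy)$, where $a$ is Borel, even in $y$, and $1\leq a\leq\Lambda$. A nonzero Radon measure $m$ is called {\it admissible}, with constant $D$, if for all balls
\begin{equation}\label{I}
\int_{|y|>r}m(B(x+y,r))\,\nu(dy)\leq Dr^{-\alpha}m(B(x,r))\,,
\end{equation}
and if for all balls and all convex $1$-Lipschitz functions $\varphi$ on $\R$
\begin{equation}\label{C}
\int_{B(x,r)}\int_{|y|<r}\frac{\delta_y\varphi(z)}{|y|^{d+\alpha}}\,dy\,m(dz)\leq Dr^{1-\alpha}m(B(x,r))\,.
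\end{equation}
The first inequality bounds the flow into a ball by the flow out of it. The second reflects the fact that the jumps are centered. There are no other restrictions.

\begin{theorem}\label{t:m}
Assume {\rm(\ref{nu})}. For a nonzero Radon measure $m$ the following are equivalent.
\begin{itemize}
\item[\rm(a)] $m$ is admissible.
\item[\rm(b)] There are $\Lambda$ and $L\in\mathcal L(\nu,\Lambda)$ such that $\int L\varphi\,dm=0$ for all $\varphi\in C_c^\infty(\R)$.
\item[\rm(c)] There are $\Lambda$ and $L\in\mathcal L(\nu,\Lambda)$ such that $\int L\varphi\,dm\leq0$ for all nonnegative $\varphi\in C_c^\infty(\R)$.
\end{itemize}
The constants $D$ and $\Lambda$ depend only on each other and on $\nu$.
\end{theorem}

For $\nu(dy)=|y|^{-d-\alpha}dy$ we get the operators of Bass and Levin \cite{BL} and of Caffarelli and Silvestre \cite{CS}. In this case (\ref{I}) is equivalent to
\begin{equation}\label{growth}
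m(B(x,R))\leq C(R/r)^{d+\alpha-\varepsilon}\,m(B(x,r))\,,\qquad x\in\R,\ 0<r<R\,,
\end{equation}
for some $C,\varepsilon>0$. One implication is Lemma~\ref{l:growth} below, and the other follows by summing over dyadic annuli. If $\alpha<1$ then (\ref{C}) always holds, because $\delta_y\varphi\leq2|y|$. So for $\alpha<1$ {\it the nonzero solutions $m\geq0$ of the equations $L^*m=0$ in this class are exactly the doubling measures satisfying} (\ref{growth}).

Together the two theorems describe the L\'evy measures for which Harnack's inequality survives all bounded measurable perturbations.

\begin{theorem}\label{t:class}
Assume {\rm(\ref{nu})}. The following are equivalent.
\begin{itemize}
\item[\rm(a)] For every $\Lambda$, Harnack's inequality holds with a common constant for all processes corresponding to $\mathcal L(\nu,\Lambda)$.
\item[\rm(b)] For every $D$, the kernel $n(x,\cdot)=\nu$ satisfies {\rm(RK)} with a common $K$ for all measures admissible with constant $D$.
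\end{itemize}
\end{theorem}

As in \cite{BS2}, $\nu$ is called a {\it $\gamma$-measure} if $\nu(B(\xi,r))\leq Cr^\gamma$ for $|\xi|=1$ and $r<1/2$.

\begin{corollary}\label{c:unstable}
Let $d\geq2$. The conditions of Theorem~{\rm\ref{t:class}} imply that $\nu$ is a $\gamma$-measure for every $\gamma<\min(d,d+1-\alpha)$. For each $\alpha\in(0,2)$ they fail for some $\nu$ satisfying {\rm(\ref{nu})} whose stable process does satisfy Harnack's inequality.
\end{corollary}

The relative Kato condition is due to Bogdan and Sztonyk \cite{BS1,BS2}, who proved that it characterizes Harnack's inequality for translation invariant homogeneous kernels. There $m$ is the Lebesgue measure, and for $d>\alpha$ our (RK) reads
$$
\int_{B(x,r)}|z-x|^{\alpha-d}\nu(A-z)\,dz\leq K'r^{\alpha-d}\int_{B(x,r)}\nu(A-z)\,dz\,,
$$
which is the integrated form of their condition. Operators which are not translation invariant are the subject of the fourth open problem at the end of \cite{BS2}.

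For measurable kernels in non-divergence form, Harnack's inequality was proved under pointwise two-sided bounds in \cite{BL,SV,CS}. Sufficient conditions in an abstract setting are given in \cite{HN}. The H\"older estimate holds under the much weaker condition (S) \cite{SS}, under which Harnack's inequality may fail \cite{BS1}. Corollary~\ref{c:S} says exactly when it fails. For divergence form operators we refer to \cite{CKW1,CKW2,KW}. The closest result in form is the theorem of Chen, Kumagai and Wang \cite{CKW1} for symmetric Dirichlet forms. It states that the {\it parabolic} Harnack inequality is equivalent to H\"older regularity, exit time estimates and a condition (UJS) on the jumps.

For second order equations in non-divergence form, the role of adjoint solutions was found by Bauman \cite{Ba}, see also \cite{FS,Es}; estimate (\ref{green}) is an analogue of the bounds in \cite{Ba,Es}. Those adjoint solutions are $A_\infty$ weights. Non-local adjoint solutions can concentrate much more. Jiang and Xu \cite{JX} recently used this to give a counterexample to integral Aleksandrov--Bakelman--Pucci estimates. Criteria for a measure to be invariant for a {\it given} L\'evy-type operator are in \cite{BO}. Theorem~\ref{t:m} solves the inverse problem, and we know of no earlier result of this kind.

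The proof of Theorem~\ref{t:H} uses no pointwise estimates of the Green function. We replace them by the classical principles of domination and of mass, and we finish with a growth argument of the type of Krylov and Safonov \cite{KS}. Theorem~\ref{t:m} follows by duality from an inequality which controls the second differences of a function by their positive parts.

Sections~\ref{s:prel} and \ref{s:pot} contain the basic estimates. Theorem~\ref{t:H} and Corollary~\ref{c:S} are proved in Sections~\ref{s:nec} and \ref{s:suf}, Theorem~\ref{t:m} in Section~\ref{s:inv}, and the remaining results in Section~\ref{s:pert}. We end with the questions which we leave open.

\section{Preliminaries}\label{s:prel}

We write $B_r=B(0,r)$. For open $U$ let $\tau_U=\inf\{t\geq0:X_t\notin U\}$ and
$$
G_Uh(x)=\int h(z)\,G_U(x,dz)=E^x\int_0^{\tau_U}h(X_t)\,dt\,.
$$
A function $u$, nonnegative or bounded, is {\it harmonic} in an open set if $u(x)=E^xu(X_{\tau_U})$ for every bounded open $U$ whose closure lies in that set. By the strong Markov property, $x\mapsto E^xF(X_{\tau_B})$ is harmonic in the ball $B$. We put $nF(z)=\int F(z+y)\,n(z,dy)$, so that $n\1_A=n_A$.

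Positive constants $c,C$ depend only on $d,\alpha,\Lambda_0$ and on the constants in the hypotheses in force. Further dependence is shown by subscripts. All our hypotheses are preserved, with the same constants, by translations and by the dilations $X_t\mapsto r^{-1}X_{r^\alpha t}$, so we often treat only one ball. From (\ref{ell}) we get
\begin{equation}\label{mom}
\int\min(|y|^2,r^2)\,n(x,dy)\leq Cr^{2-\alpha},\qquad n(x,\{|y|>r\})\geq cr^{-\alpha}.
\end{equation}
For the second bound, use the first one and (\ref{ell}) at a large multiple of $r$.

\begin{lemma}\label{l:exit}
Let $B=B(x,r)$. Then $P^x(\tau_B\leq t)\leq Ctr^{-\alpha}$, $G_B1\leq Cr^\alpha$, and $G_B1\geq cr^\alpha$ on $B(x,r/2)$. If $F\geq0$ vanishes near $\overline B$, then
\begin{equation}\label{IW}
E^zF(X_{\tau_B})=G_B(nF)(z)\,,\qquad z\in B\,.
\end{equation}
\end{lemma}
\pf Take $\varphi\in C_c^\infty(B)$ with $0\leq\varphi\leq1=\varphi(x)$ and $|L\varphi|\leq Cr^{-\alpha}$. Stopping at $t\wedge\tau_B$ gives the first bound, and with it the lower bound for $G_B1$. Test functions vanishing near $\overline B$ give
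$E^zF(X_{t\wedge\tau_B})=E^z\int_0^{t\wedge\tau_B}nF(X_s)\,ds$, first for smooth $F$ and then for all $F$ as in the statement. For $F=\1_{B(x,2r)^c}$ we have $nF\geq cr^{-\alpha}$ on $B$. Hence $G_B1\leq Cr^\alpha$. Letting $t\to\infty$ we obtain the Ikeda--Watanabe formula (\ref{IW}).\qed

In particular,
\begin{equation}\label{far}
P^z\big(X_{\tau_{B(x,\kappa r)}}\notin B(x,r)\big)\leq C\kappa^\alpha,\qquad z\in B(x,\kappa r),\ 0<\kappa\leq1/2\,.
\end{equation}

\begin{lemma}\label{l:bar}
If $0<\kappa\leq1$ then $G_{B(x,4r)}\1_{B(x,\kappa r)}\geq c_\kappa r^\alpha$ on $\overline{B(x,2r)}$. If $u\geq0$ is harmonic in $B(x,5r)$ then
\begin{equation}\label{chain}
\inf_{B(x,2r)}u\geq c\inf_{B(x,r)}u\,.
\end{equation}
\end{lemma}
\pf Let $x=0$, $r=1$ and $g(z)=e^{-k|z|^2}$. By (\ref{ell}) and (\ref{mom}),
$$
\frac{Lg(z)}{g(z)}=\int\big(e^{-k|y|^2}\cosh(2kz\cdot y)-1\big)\,n(z,dy)\geq ck^{1+\alpha/2}|z|^2-Ck^{\alpha/2}.
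$$
We fix $k$ so that this is nonnegative for $|z|\geq\kappa$. Let $\Psi$ be smooth and convex, zero on $(-\infty,e^{-9k}]$ and positive elsewhere, with $\Psi(1)=1$. Put $\varphi=\Psi(g)$. Then $\varphi\in C_c^\infty(B_4)$, $\varphi\geq c_\kappa$ on $\overline{B_2}$, and $L\varphi\geq\Psi'(g)Lg\geq-C_\kappa\1_{B_\kappa}$. The first claim follows from $\varphi=-G_{B_4}L\varphi$. Next take $\kappa=1/2$ and $U=B_4\setminus\overline{B_{1/2}}$. For $z\in B_2$ we have
$c\leq\varphi(z)\leq E^z\varphi(X_{\tau_U})\leq P^z(X_{\tau_U}\in\overline{B_{1/2}})$, which gives (\ref{chain}).\qed

\begin{lemma}\label{l:osc}
Assume {\rm(O)}. For every $\eta>0$ there is $\kappa>0$ such that $\osc_{B(x,\kappa r)}u\leq\eta$ whenever $0\leq u\leq1$ and $u$ is harmonic in $B(x,r)$.
\end{lemma}
\pf Let $o(s)=\osc_{B(x,s)}u$ for $s\leq r$, and let $0<q\leq1/2$. In the mean value formula for $B(x,qs)$ we replace $u$, outside $B(x,s)$, by $\inf_{B(x,s)}u$. By (\ref{far}) the error is at most $Cq^\alpha$. Applying (O) to the new harmonic function we get $o(\theta qs)\leq(1-\theta)o(s)+Cq^\alpha$. Hence $o((\theta q)^kr)\leq(1-\theta)^k+Cq^\alpha/\theta$, and it remains to choose $q$ and $k$.\qed

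\begin{lemma}\label{l:ex}
If {\rm(O)} holds then there is an excessive measure.
\end{lemma}
\pf Let $U^b$, $b>0$, be the resolvent of $X$ and let $f$ be bounded. For every ball $B$, Dynkin's formula gives $U^bf(x)=G_B(f-bU^bf)(x)+E^xU^bf(X_{\tau_B})$. Taking small balls and using Lemmas~\ref{l:exit} and \ref{l:osc} we see that $U^bf$ is continuous. Also, $U^1\1_{B_1}>0$ by Lemma~\ref{l:bar}.

For $0<q<1/2$ let $m_q=U^q(0,\cdot)/U^q(0,B_1)$. The resolvent equation yields $(b-q)m_qU^b\leq m_q$ for $b>q$. In particular $m_q(U^1\1_{B_1})\leq2$, so the measures $m_q$ are locally uniformly bounded. Let $m$ be a vague limit point as $q\to0$. Then $m(\overline{B_1})\geq1$, and $bmU^b\leq m$ by the continuity just proved. For $0\leq f\in C_c^\infty(\R)$ the function $t\mapsto P_tf(x)$ is continuous, so $(\frac ktU^{k/t})^kf\to P_tf$ pointwise as $k\to\infty$. By Fatou's lemma $m(P_tf)\leq m(f)$.\qed

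\section{Estimates of potentials}\label{s:pot}

In this section $m$ is an excessive measure, and $g,h$ are bounded nonnegative functions.

\begin{lemma}\label{l:mass}
Let $B$ be a ball and let $g$ vanish outside a compact set $E\subset B$. If $G_Bg\leq G_Bh$ on $E$, then $\int_Bg\,dm\leq\int_Bh\,dm$.
\end{lemma}
\pf By the strong Markov property at the entrance time of $E$, the bounded function $w=G_B(h-g)$ is nonnegative everywhere. Let $m_t(A)=\int_BP^x(X_t\in A,\,t<\tau_B)\,m(dx)$. Then $m_t\leq\1_Bm$, and $m_t(B)\to m(B)$ as $t\to0$. Thus $m_t\to\1_Bm$ in total variation. By the Markov property,
$$
0\leq\int_Bw\,dm-m_t(w)=\int_0^tm_s(h-g)\,ds\,.
$$
We divide by $t$ and let $t\to0$.\qed

\begin{lemma}\label{l:two}
We have $m(B(x,2r))\leq Cm(B(x,r))$. Furthermore, for $0<\kappa\leq1$,
\begin{equation}\label{two}
\inf_{B(x,\kappa r)}G_{B(x,r)}h\leq C_\kappa[h]_{x,r}\,,\qquad
[h]_{x,r/4}\leq C\sup_{B(x,r/2)}G_{B(x,r)}h\,.
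\end{equation}
\end{lemma}
\pf We apply Lemma~\ref{l:mass} three times. First let $B=B(x,4r)$ and $E=\overline{B(x,2r)}$. By Lemmas~\ref{l:exit} and \ref{l:bar}, $G_B\1_E\leq CG_B\1_{B(x,r)}$ on $E$. This gives the doubling property. In particular $m$ charges every ball.

Now let $B=B(x,r)$, and let $I$ and $M$ be the infimum and the supremum in (\ref{two}). On $E=\overline{B(x,\kappa r/2)}$ we have $G_B(cIr^{-\alpha}\1_E)\leq I\leq G_Bh$, hence $cIr^{-\alpha}m(E)\leq\int_Bh\,dm$. On $E=\overline{B(x,r/4)}$ we have $G_B(h\1_E)\leq M\leq G_B(CMr^{-\alpha})$, hence $\int_Eh\,dm\leq CMr^{-\alpha}m(B)$. Doubling now yields (\ref{two}).\qed

We will often use the following consequence of doubling: $[h]_{x,s}\leq C_\kappa[h]_{x,r}$ if $\kappa r\leq s\leq r$. The next lemma turns bounds for averages into pointwise bounds.

\begin{lemma}\label{l:morrey}
Assume {\rm(O)}. Let $0<\varepsilon\leq\alpha$ and $\omega(s)=\max(s^\varepsilon,s^\alpha)$. If $[h]_{z,s}\leq N\omega(s)$ for all $z$ and $s$, then $G_{B(z,s)}h\leq C_\varepsilon N\omega(s)$ for all $z$ and $s$.
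\end{lemma}
\pf The number $Q=\sup_{z,s}\|G_{B(z,s)}h\|_\infty/\omega(s)$ is finite because $h$ is bounded. We may assume that $Q>0$. Choose $z$, $s$ and $x\in B(z,s)$ with $G_{B(z,s)}h(x)\geq Q\omega(s)/2$. Then $w=G_{B(x,2s)}h$ satisfies $w(x)\geq Q\omega(s)/2$ and $0\leq w\leq4Q\omega(s)$.

Let $B'=B(x,8^{-1/\varepsilon}s)$. We have $w=G_{B'}h+u$, where $u(y)=E^yw(X_{\tau_{B'}})$ and $G_{B'}h\leq Q\omega(s)/8$. Thus $u(x)\geq3Q\omega(s)/8$. By Lemma~\ref{l:osc} there is $\kappa$, independent of $h$ and $Q$, such that $w\geq u\geq Q\omega(s)/4$ on $B(x,\kappa s)$. By (\ref{two}),
$Q\omega(s)/4\leq C_\kappa[h]_{x,2s}\leq4C_\kappa N\omega(s)$.\qed

\section{Necessity of relative Kato condition}\label{s:nec}

\begin{lemma}\label{l:nec}
Harnack's inequality implies {\rm(O)}. It also implies {\rm(RK)} and {\rm(\ref{green})} for every excessive measure.
\end{lemma}
\pf If $0\leq u\leq1$ is harmonic in $B(x,r)$, then one of $u$ and $1-u$ is at least $1/2$ at $x$. By (H) it is at least $c$ on $B(x,r/2)$, which gives (O).

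Let $A\subset B(x,2r)^c$ and $h=n_A\1_{B(x,r)}$. By (\ref{far}) we may fix $\kappa\in(0,1/4)$ so that, with $r_j=\kappa^jr$ and $B^j=B(x,r_j)$,
$$
P^x\big(X_{\tau_{B^{j+1}}}\in B(x,r_j/2)\big)\geq1/2\,,\qquad j\geq0\,.
$$
Put $u_j=G_{B^j}h$. By (\ref{IW}), $u_j$ agrees on $B^j$ with the nonnegative harmonic function $z\mapsto P^z(X_{\tau_{B^j}}\in A)$. The strong Markov property, (H) and (\ref{two}) give
$$
u_j(x)-u_{j+1}(x)=E^xu_j(X_{\tau_{B^{j+1}}})\geq\frac12\inf_{B(x,r_j/2)}u_j\geq c\sup_{B(x,r_j/2)}u_j\geq c[h]_{x,r_j/4}\,.
$$
We sum over $j$ and use (H) and (\ref{two}) again:
$$
\sum_{j\geq0}[h]_{x,r_j/4}\leq Cu_0(x)\leq C\inf_{B(x,r/2)}u_0\leq C[h]_{x,r}\,.
$$
By doubling this yields (RK).

Finally, let $h\geq0$ be any bounded function, and now take $r_j=2^{-j}r$. The function $w_j=G_{B^j}h-G_{B^{j+1}}h$ is harmonic in $B^{j+1}$, and $0\leq w_j\leq G_{B^j}h$. By (H) and (\ref{two}), $w_j(x)\leq C\inf_{B^{j+2}}w_j\leq C[h]_{x,r_j}$. Therefore
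$$
G_{B(x,r)}h(x)=\sum_jw_j(x)\leq C\int_0^{2r}[h]_{x,s}\,\frac{ds}s\,.
$$
This is (\ref{green}), by Fubini's theorem.\qed

\section{Sufficiency of relative Kato condition}\label{s:suf}

In the next two lemmas we assume (O), and (RK) for one excessive measure $m$. The main step is a version of Lemma~\ref{l:osc} in which the size of $u$ outside the ball plays no role.

\begin{lemma}\label{l:notail}
For every $\eta>0$ there is $\kappa>0$ such that
$$
\osc_{B(x,\kappa r)}u\leq\eta\sup_{B(x,r)}u
$$
for every bounded $u\geq0$ which is harmonic in $B(x,r)$.
\end{lemma}
\pf Let $x=0$, $r=1$ and $M=\sup_{B_1}u$. Put $F=u\1_{B_1^c}$ and $h=\1_{B_{3/4}}nF$; the function $h$ is bounded. Fix $z\in B_{1/4}$. By (\ref{IW}), $G_{B(z,1/2)}h\leq u\leq M$ on $B(z,1/2)$, so (\ref{two}) gives $[h]_{z,1/8}\leq CM$.

Let $H(t)=\int_0^t[h]_{z,s}\,ds/s$. Condition (RK) extends from indicators to $F$ by linearity and monotone convergence. It says that $H(t)\leq KtH'(t)$ for almost all $t\leq1/8$. Hence $t^{-1/K}H(t)$ is nondecreasing on $(0,1/8]$, and $H(1/8)\leq CM$. Since $[h]_{z,s}\leq CH(2s)$, we obtain with $\varepsilon=\min(1/K,\alpha)$
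$$
[h]_{z,s}\leq CMs^\varepsilon,\qquad z\in B_{1/4},\ s\leq1/8\,.
$$
Let $\tilde h=h\1_{B_{1/8}}$, and let $B(z,s)$ meet $B_{1/8}$. If $s\leq1/8$ then the last bound applies. If $s>1/8$ then $m(B(z,s))\geq cm(B_{1/8})$, and so $[\tilde h]_{z,s}\leq CMs^\alpha$. Lemma~\ref{l:morrey} now gives $G_{B_s}\tilde h\leq CMs^\varepsilon$ for $s\leq1/8$. By (\ref{IW}),
$$
u(z)=E^z(u\1_{B_1})(X_{\tau_{B_s}})+G_{B_s}\tilde h(z)\,,\qquad z\in B_s\,.
$$
We choose $s$ so that the second term is at most $\eta M/2$. The first term takes values in $[0,M]$ on $\R$ and is harmonic in $B_s$, so Lemma~\ref{l:osc} completes the proof.\qed

\begin{lemma}\label{l:suf}
Harnack's inequality holds.
\end{lemma}
\pf Let $u\geq0$ be bounded and harmonic in $B_{11}$. Iterating (\ref{chain}) we find $N>0$ such that
\begin{equation}\label{poly}
\inf_{B_1}u\geq cs^N\inf_{B(x,s)}u\,,\qquad x\in B_1,\ s\leq1\,.
\end{equation}
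Let $Q=\sup_{z\in B_1}(1-|z|)^Nu(z)$. Choose $x\in B_1$ with $(1-|x|)^Nu(x)\geq Q/2$, and put $r=(1-|x|)/2$. On $B(x,r)$ we have $u\leq Qr^{-N}\leq2^{N+1}u(x)$. Lemma~\ref{l:notail} with $\eta=2^{-N-2}$ shows that $u\geq u(x)/2$ on $B(x,\kappa r)$. By (\ref{poly}),
$$
\inf_{B_1}u\geq cr^Nu(x)\geq cQ\geq c\sup_{B_{1/2}}u\,.
$$
If $u\geq0$ is harmonic in $B_{12}$ but unbounded, we apply this to the functions $E^z(u\wedge k)(X_{\tau_{B_{11}}})$ and let $k\to\infty$. Scaling and a chain of balls give (H).\qed

{\it Proof of Theorem~{\rm\ref{t:H}}}. Lemma~\ref{l:nec} gives (a)$\Rightarrow$(c) and (\ref{green}). Lemma~\ref{l:ex} gives (c)$\Rightarrow$(b), and Lemma~\ref{l:suf} gives (b)$\Rightarrow$(a).\qed

{\it Proof of Corollary~{\rm\ref{c:S}}}. We only need to verify (O). If $n$ does not depend on $x$, then $X$ is a L\'evy process whose exponent is comparable to $|\xi|^\alpha$. Its density satisfies $|\nabla p_t|\leq Ct^{-(d+1)/\alpha}$. With Lemma~\ref{l:exit} this shows that $\|p_t(\cdot-z)-p_t\|_1\to0$ as $|z|t^{-1/\alpha}\to0$. If $0\leq u\leq1$ is harmonic in $B_1$, then $|u-P_tu|\leq Ct$ on $B_{1/2}$. We get (O) by choosing first $t$ and then $\theta$ small.

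Under (S) we follow the covering argument of \cite{KS}. Let $Q$ be a cube with center $z$ and side $18s$, and let $u\geq0$ be harmonic in a large fixed multiple of $Q$. Suppose that $|Q\cap\{u<t\}|\leq q|Q|$, where $q=\min(1,\lambda(4/18)^d)/2$. By (S) with $r=4s$, the rate of jumps from points of $B(z,s)$ to $\{u\geq t\}\setminus B(z,2s)$ is at least $cs^{-\alpha}$. Lemma~\ref{l:exit} gives $u\geq ct$ on $B(z,s/2)$. By (\ref{chain}), $u\geq c_0t$ on the tripled cube $3Q$, with $c_0<1$.

Now let $0\leq u\leq1$ be harmonic in $B_1$, and let $Q_0$ be a small fixed cube centered at $0$. Put $E_k=Q_0\cap\{u\geq c_0^k/2\}$. Replacing $u$ by $1-u$ if necessary, we have $|E_0|\geq|Q_0|/2$. If $|E_k|\geq(1-q)|Q_0|$ then $E_{k+1}=Q_0$. Otherwise the Calder\'on--Zygmund lemma \cite[Lemma 4.2]{CC} gives $|E_k|\leq(1-q)|E_{k+1}|$, because the parent of each dyadic cube in which $E_k$ has density above $1-q$ lies in $E_{k+1}$. After a bounded number of steps $E_k=Q_0$, and (O) follows.\qed

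\section{Invariant measures}\label{s:inv}

From now on $\nu$ satisfies (\ref{nu}), and constants may depend on $\nu$. The measures admissible with constant $D$ form a convex cone which is invariant under translations and dilations.

\begin{lemma}\label{l:ca}
In Theorem~{\rm\ref{t:m}}, {\rm(c)} implies {\rm(a)}.
\end{lemma}
\pf The integral in (c) is well defined, because the negative part of $L\varphi$ is bounded and has compact support. It suffices to consider the ball $B_1$. Take a test function with $\1_{B_{1/2}}\leq\varphi\leq\1_{B_1}$. Then (c) gives
$$
\int_{|z|\geq1}\nu(B(z,1/2))\,m(dz)\leq Cm(B_1)\,.
$$
By (\ref{nu}) this implies that $m$ is doubling. Using the same bound for $B_2$, we see that the left side of (\ref{I}) is at most
$$
Cm(B_2)+\int_{|z|\geq2}\nu(B(z,1))\,m(dz)\leq Cm(B_1)\,.
$$

Let $\varphi$ be convex and $1$-Lipschitz. By mollification and Fatou's lemma we may assume it to be smooth. Adding a constant we have $0\leq\varphi\leq6$ on $B_3$. Let $\chi\in C_c^\infty(B_2)$, $\1_{B_1}\leq\chi\leq1$. Then
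$$
\delta_y(\chi\varphi)(z)=\chi(z)\delta_y\varphi(z)+\varphi(z)\delta_y\chi(z)+\sum_\pm\big(\chi(z\pm y)-\chi(z)\big)\big(\varphi(z\pm y)-\varphi(z)\big).
$$
For $|y|<1$ this is at least $\chi\delta_y\varphi-C|y|^2\1_{B_3}$. For $|y|\geq1$ we use $\delta_y(\chi\varphi)\geq-2\chi\varphi$. Hence
$$
L(\chi\varphi)\geq\frac12\1_{B_1}\int_{|y|<1}\delta_y\varphi\,|y|^{-d-\alpha}dy-C\1_{B_3}\,,
$$
and (\ref{C}) follows from (c) and doubling.\qed

In the rest of the section $m$ is admissible with constant $D$.

\begin{lemma}\label{l:growth}
Inequality {\rm(\ref{growth})} holds with some $C$ and $\varepsilon\in(0,\alpha)$.
\end{lemma}
\pf By (\ref{I}) and (\ref{nu}), $r^d\int_{|z-x|\geq r}|z-x|^{-d-\alpha}m(dz)\leq Cr^{-\alpha}m(B(x,r))$. Let $F(s)=s^{-d-\alpha}m(B(x,s))$ and
$$
H(r)=\int_r^\infty F(s)\,\frac{ds}s=\frac1{d+\alpha}\int\max(r,|z-x|)^{-d-\alpha}m(dz)\,.
$$
Then $cF\leq H\leq CF$. As $F(r)=-rH'(r)$ almost everywhere, $r^\varepsilon H(r)$ is nonincreasing for small $\varepsilon$.\qed

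We fix this $\varepsilon$. Our aim is the following inequality.

\begin{lemma}\label{l:key}
For all $f\in C_c^\infty(\R)$,
\begin{equation}\label{key}
\iint|\delta_yf(x)|\,\nu(dy)\,m(dx)\leq C\iint(\delta_yf(x))_+\,\nu(dy)\,m(dx)<\infty\,.
\end{equation}
\end{lemma}

We compare both sides with a sum of local distances from affine functions $\ell$, in the manner of Dorronsoro \cite{Do}. Let
$$
\beta(x,r)=\inf_\ell\,r^{-d}\int_{B(x,r)}|f-\ell|\,dz\,,\qquad S=\sum_rr^{-\alpha}\int\beta(x,r)\,m(dx)\,.
$$
Here and below, sums over radii run through integer powers of $2$. If $f$ is supported in $B_R$, then $\beta(\cdot,r)\leq C_fr^2\1_{B_{2R}}$ for $r\leq R$, and $\beta(\cdot,r)\leq C_fr^{-d}\1_{B_{2r}}$ for $r>R$. Thus $S<\infty$ by (\ref{growth}).

We have $\beta(x,r)\leq2^d\beta(z,2r)$ for $|z-x|<r$. Average this over $z$ with respect to $m$, and use doubling and Fubini's theorem. For every measure $\mu$ such that $\mu(B(z,r))\leq q\,m(B(z,r))$ for all $z$, we get
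\begin{equation}\label{avg}
\int\beta(x,r)\,\mu(dx)\leq Cq\int_{\{z:\ \mu(B(z,r))>0\}}\beta(z,2r)\,m(dz)\,.
\end{equation}
Let $\rho\in C_c^\infty(B_1)$ be an even probability density, positive on $\overline{B_{1/2}}$. Put $\rho_r=r^{-d}\rho(\cdot/r)$ and $g_r=f*(\rho_{r/2}-\rho_r)$. The last convolution annihilates affine functions, so
\begin{equation}\label{gr}
|g_r(x)|+r^2|\nabla^2g_r(x)|\leq C\beta(x,r)\,.
\end{equation}

The measure $m$ may be singular, so the right side of (\ref{key}) may involve only a Lebesgue null set of centers $x$. The next lemma shows that it still controls the distance from concave functions. Put
$$
e(f)=\inf_{\psi\ {\rm concave}}\int_{B_3}|f-\psi|\,dx\,,\qquad
\pi(f)=\int_{B_4}\int_{B_1}(\delta_yf(x))_+\,dy\,m(dx)\,,
$$
$$
\|f\|=\sum_{s\leq8}s^{-\alpha+\varepsilon/2}\int_{B_5}\beta(x,s)\,m(dx)\,.
$$

\begin{lemma}\label{l:conc}
For every $\eta>0$ there is $C_\eta$ such that $m(B_1)e(f)\leq\eta\|f\|+C_\eta\pi(f)$ for all smooth $f$ and all $m$ admissible with constant $D$.
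\end{lemma}
\pf We normalize $m(B_1)=1$. The term $s=8$ of $\|f\|$ controls $\inf_\ell\int_{B_7}|f-\ell|$, and hence $e(f)$. If the lemma fails, there are $m_k$ and $f_k$ such that
$$
\|f_k\|=1\,,\qquad \pi(f_k)\to0\,,\qquad e(f_k)>\eta\,,
$$
where the first two quantities refer to $m_k$. Subtracting affine functions we make $f_k$ bounded in $L^1(B_7)$.

Suppose that a measure $\mu$ on $B_4$ satisfies
\begin{equation}\label{sub}
\mu(B(z,s))\leq Cs^{\varepsilon-\alpha}m_k(B(z,s))\,,\qquad z\in\R,\ s\leq1\,.
\end{equation}
For dyadic $t\leq1$ we have $f-f*\rho_t=\sum_{s\leq t}g_s$. Therefore (\ref{avg}) and (\ref{gr}) yield
\begin{equation}\label{appr}
\int|f_k-f_k*\rho_t|\,d\mu\leq Ct^{\varepsilon/2}.
\end{equation}
By (\ref{growth}), $m_k(B(z,s))\geq cs^{d+\alpha-\varepsilon}$ for $z\in B_5$ and $s\leq1$. So the Lebesgue measure on $B_4$ satisfies (\ref{sub}). For fixed $t$ the functions $f_k*\rho_t$ are bounded in $C^1(\overline{B_4})$. By (\ref{appr}), a subsequence of $f_k$ converges in $L^1(B_4)$ to some $f$. We will show that $f$ is concave on $B_3$. This gives $e(f_k)\to0$ along the subsequence, a contradiction.

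For $0<\sigma\leq1$ we approximate the Lebesgue measure on $B_3$ by
$$
\mu_{k,\sigma}(A)=\int_{B_3}\frac{m_k(A\cap B(x,\sigma))}{m_k(B(x,\sigma))}\,dx\,.
$$
We have $\mu_{k,\sigma}\leq C\sigma^{\varepsilon-\alpha}m_k$, and $\mu_{k,\sigma}(B(z,s))\leq|B(z,2s)|$ for $s\geq\sigma$. Thus $\mu_{k,\sigma}$ satisfies (\ref{sub}), with a constant independent of $k$ and $\sigma$.

Let $0\leq\zeta\in C_c^\infty(B_3\times B_1)$ and $b(x)=\int\zeta(x,y)\,dy$. We write
$$
T_k(x):=\int\zeta(x,y)\,\delta_yf_k(x)\,dy=R_k(x)-2b(x)(f_k-f_k*\rho_t)(x)\,.
$$
The Lipschitz constant of $R_k$ is at most $C_{\zeta,t}$, since $R_k$ consists of integrals of $f_k$ against smooth kernels. Hence $|\int R_k\,dx-\int R_k\,d\mu_{k,\sigma}|\leq C_{\zeta,t}\sigma$. Also $\int T_k\,d\mu_{k,\sigma}\leq C_{\zeta,\sigma}\pi(f_k)$. Using (\ref{appr}) for both measures we obtain
$$
\int T_k\,dx\leq C_{\zeta,\sigma}\pi(f_k)+C_{\zeta,t}\sigma+C_\zeta t^{\varepsilon/2}.
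$$
We let $k\to\infty$, then $\sigma\to0$, and then $t\to0$. It follows that $\delta_yf(x)\leq0$ for almost all $(x,y)\in B_3\times B_1$. So $f*\rho_t$ is concave on $B_{3-t}$ for all small $t$, and $f$ agrees almost everywhere on $B_3$ with a concave function.\qed

{\it Proof of Lemma~{\rm\ref{l:key}}}. We first bound the left side of (\ref{key}) by $CS$. We have $f=\sum_rg_r$ pointwise. By (\ref{gr}),
$$
|\delta_yg_r(x)|\leq
\begin{cases}
C|y|^2r^{-2}\beta(x,2r)\,,&|y|\leq r\,,\\
C\big(\beta(x+y,r)+\beta(x-y,r)+\beta(x,r)\big)\,,&|y|>r\,.
\end{cases}
$$
By (\ref{I}), the measure $\mu=m*(\1_{\{|y|>r\}}\nu)$ satisfies the assumption of (\ref{avg}) with $q=Dr^{-\alpha}$. Consequently
$\iint|\delta_yg_r|\,d\nu\,dm\leq Cr^{-\alpha}\int\beta(x,2r)\,m(dx)$, and we sum over $r$.

It remains to show that $S\leq CP$, where $P=\iint(\delta_yf)_+\,d\nu\,dm$. Let $\ell$ realize $\beta(0,3)$, and let $\psi$ be concave on $B_3$ with $\int_{B_3}|f-\psi|\leq\int_{B_3}|f-\ell|$. The convex function $\ell-\psi$ has $L^1(B_3)$ norm at most $C\beta(0,3)$. Its Lipschitz constant on $B_2$ is therefore at most $C\beta(0,3)$. Let $\varphi$ be a convex extension from $B_2$ to $\R$ with the same Lipschitz constant. Comparing $\varphi$ with a supporting affine function at $x\in B_1$ we get
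$$
\beta(x,s)\leq s^{-d}\int_{B_3}|f-\psi|\,dz+\frac12s^{-d}\int_{|y|<s}\delta_y\varphi(x)\,dy\,,\qquad s\leq1\,.
$$
We multiply by $s^{-\alpha}$, sum over $s=2^{-1},\dots,2^{-k}$, integrate and use (\ref{C}). Taking the infimum over $\psi$ we find
$$
\sum_{i=1}^k2^{i\alpha}\int_{B_1}\beta(x,2^{-i})\,m(dx)\leq Cm(B_1)\beta(0,3)+C_km(B_1)e(f)\,.
$$
It is essential that the first constant does not depend on $k$. Lemma~\ref{l:conc} with $\eta=1/C_k$ bounds the right side by
$$
C\int_{B_1}\beta(x,4)\,m(dx)+\|f\|+C_k'\pi(f)\,.
$$
Apply the resulting inequality to $f(z+r\,\cdot)$ and to the measure $m(z+r\,\cdot)$. Then integrate with respect to $r^{-d-\alpha}dz$ and sum over $r$. Each of the $k$ terms on the left gives $|B_1|S$. The first term on the right gives at most $CS$, and the second gives $C\sum_{s\leq8}s^{\varepsilon/2}S$. The third gives at most $C_k''P$, because $\sum_{r>|y|}r^{-d-\alpha}\leq C|y|^{-d-\alpha}$. Thus
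$$
kS\leq CS+C_k''P\,.
$$
Since $S<\infty$, it suffices to fix $k>C$.\qed

{\it Proof of Theorem~{\rm\ref{t:m}}}. By Lemma~\ref{l:ca} we only need (a)$\Rightarrow$(b). On $L^1(m\otimes\nu)$ consider the sublinear functional
$$
p(F)=\iint(\Lambda F_+-F_-)\,d\nu\,dm=\sup_{1\leq a\leq\Lambda}\iint aF\,d\nu\,dm\,.
$$
For $\Lambda$ large, Lemma~\ref{l:key} says that $p\geq0$ on the subspace of functions $\delta_yf(x)$, $f\in C_c^\infty(\R)$. By the Hahn--Banach theorem, the zero functional on this subspace extends to a linear functional dominated by $p$. The extension is given by a bounded function $a$, and the domination means that $1\leq a\leq\Lambda$ almost everywhere. We modify $a$ on a null set and replace it by its even part in $y$.\qed

\section{Measurable perturbations of stable operators}\label{s:pert}

{\it Proof of Theorem~{\rm\ref{t:class}}}. Assume (b), and let $X$ correspond to $L\in\mathcal L(\nu,\Lambda)$. Condition (S) holds, so (O) holds and there is an excessive measure $m$. For $0\leq\varphi\in C_c^\infty(\R)$ we have
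$$
0\geq m(P_t\varphi)-m(\varphi)=\int_0^tmP_s(L\varphi)\,ds\,.
$$
The measures $mP_s$ increase to $m$ as $s\downarrow0$; see the proof of Lemma~\ref{l:mass}. Hence $\int L\varphi\,dm\leq0$. By Theorem~\ref{t:m}, $m$ is admissible with a constant depending only on $\Lambda$ and $\nu$. By (b), (RK) holds for $\nu$, and so for $a\nu$. Theorem~\ref{t:H} gives (a).

Assume (a), and let $m$ be admissible with constant $D$. Take $a$ and $\Lambda$ from Theorem~\ref{t:m}(b). We do not know that this kernel has a process with excessive measure $m$, so we regularize. For $\sigma>0$ let
$$
w=m*\rho_\sigma\,,\qquad q(x,y)=\int\rho_\sigma(x-z)\,a(z,y)\,m(dz)\,.
$$
Then $1\leq q/w\leq\Lambda$, and $m^\sigma=w\,dx$ is admissible with constant $D$. Testing the invariance of $m$ with $\rho_\sigma(x-\cdot)$ we get
$$
\int\delta_y[q(\cdot,y)](x)\,\nu(dy)=0\,.
$$
By doubling, $|\delta_yw(x)|+|\delta_y[q(\cdot,y)](x)|\leq C_\sigma|y|^2w(x)$ for $|y|\leq\sigma$. Given $\eta>0$ we can therefore choose $t\in(0,\sigma)$ such that
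\begin{equation}\label{almost}
\frac12\int_{|y|\leq t}\delta_yw(x)\,\nu(dy)\leq\eta w(x)\,,\qquad
\int_{|y|>t}\big(q(x-y,y)-q(x,y)\big)\,\nu(dy)\leq\eta w(x)\,.
\end{equation}
Let $Q_s$ be the semigroup of the symmetric L\'evy process with L\'evy measure $\1_{\{|y|\leq t\}}\nu$. We run this process, and at the times of an independent Poisson process of rate $b=\Lambda\nu(\{|y|>t\})$ we apply the Markov kernel
$$
JF(x)=F(x)+\frac1b\int_{|y|>t}\big(F(x+y)-F(x)\big)\frac{q(x,y)}{w(x)}\,\nu(dy)\,.
$$
The resulting process corresponds to an operator in $\mathcal L(\nu,\Lambda)$. It satisfies (H) with a constant independent of $\sigma$ and $\eta$. The first inequality in (\ref{almost}), Dynkin's formula and Fatou's lemma give $Q_sw\leq e^{\eta s}w$. The second says that $m^\sigma J\leq(1+\eta/b)m^\sigma$. Conditioning on the Poisson times we get $m^\sigma P_s\leq e^{2\eta s}m^\sigma$.

For such a measure the proof of Lemma~\ref{l:mass} gives
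$$
\int_Bg\,dm^\sigma\leq\int_Bh\,dm^\sigma+2\eta\int_BG_Bh\,dm^\sigma.
$$
Since $m^\sigma$ is doubling by Lemma~\ref{l:growth}, both inequalities (\ref{two}) hold with an additional term $C\eta r^{2\alpha}\|h\|_\infty$. These terms are summable over the radii $r_j$ in the proof of Lemma~\ref{l:nec}. The kernel of our process lies between $\nu$ and $\Lambda\nu$, so that proof yields
$$
\int_0^r[h]_{x,s}\,\frac{ds}s\leq K[h]_{x,r}+C\eta r^\alpha,\qquad h(z)=\nu(A-z),\ A\subset B(x,2r)^c.
$$
Here the averages refer to $m^\sigma$, and $K$ depends only on $D$ and $\nu$. We let $\eta\to0$ and obtain (RK) for $m^\sigma$.

Finally we let $\sigma\to0$. Suppose that $m(\partial B(x,r))=0$, and let $F\geq0$ be continuous with compact support outside $\overline{B(x,2r)}$. Then $h=\nu*F$ is continuous near $\overline{B(x,r)}$. Its averages converge for almost all $s<r$ and for $s=r$, so by Fatou's lemma the inequality in (RK) holds for $h$ and $m$. Both sides are Radon measures acting on $F$. The inequality thus holds for Borel sets $A$ disjoint from $\overline{B(x,2r)}$. Approximating an arbitrary radius from below gives (b).\qed

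{\it Proof of Corollary~{\rm\ref{c:unstable}}}. Let $\gamma_*=\min(d,d+1-\alpha)$. By homogeneity $\nu$ is a $1$-measure. It is enough to prove that if $\nu$ is a $\gamma$-measure, $\gamma<\sigma<\gamma_*$ and $\sigma\leq\gamma+\alpha$, then $\nu$ is a $\sigma$-measure.

We claim that $\mu=|z|^{-\sigma}dz$ is admissible. By scaling we take $r=1$. The mass $\mu(B(x,1))$ is comparable to $(1+|x|)^{-\sigma}$. So in (\ref{I}) only the region $|x+y|\leq|x|/4$, for $|x|>4$, needs attention. It contributes at most
$$
C\sum_{s\geq1}s^{-\sigma}s^\gamma|x|^{-\gamma-\alpha}\leq C|x|^{-\sigma}.
$$
The Lebesgue measure satisfies (\ref{C}), by Lemma~\ref{l:ca} with $a=1$. This gives (\ref{C}) for $\mu$ if $|x|>2$. If $|x|\leq2$, the annulus $s/2\leq|z|<s$, where $s\leq4$, contributes at most
$$
Cs^{d-\sigma}\Big(s^{1-\alpha}+\int_{s\wedge1}^1t^{-\alpha}dt\Big)\,.
$$
Here we used (\ref{C}) for the Lebesgue measure when $|y|<s$, and $\delta_y\varphi\leq2|y|$ otherwise. These terms are summable because $\sigma<\gamma_*$. The claim follows.

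The measures $m=(1+(t/|z|)^\sigma)\,dz$, $0<t<1/2$, are thus admissible with a common constant. Note that $m(B_t)$ is comparable to $t^d$, and $m(B_1)$ to $1$. Let $|\xi|=1$, $0<s<t$, $h(z)=\nu(B(4\xi,s)-z)$ and $I=\int_{B_t}h\,dm$. By Fubini's theorem $\int_{B_1}h\,dz\leq Cs^d$. By (RK), $[h]_{0,t}\leq C[h]_{0,1}$, and so
$$
t^{\alpha-d}I\leq C(I+s^d)\,.
$$
Since $d>\alpha$, we may fix $t$ so small that this gives $I\leq Cs^d$. On the other hand, $I\geq ct^\sigma s^{d-\sigma}\nu(B(4\xi,s/2))$. Hence $\nu$ is a $\sigma$-measure.

For the last assertion choose $\max(\alpha-1,0)<b<\min(\alpha,d-1)$ and let
$$
\nu(dy)=|y|^{-d-\alpha}\big(|y|/|y'|\big)^b\,dy\,,\qquad y'=(y_2,\dots,y_d)\,.
$$
This is not a $\gamma$-measure for $\gamma>d-b$, and $d-b<\gamma_*$. For $|y|>1$, both $\int_{B(y,1/2)}|y-z|^{\alpha-d}\nu(dz)$ and $\nu(B(y,1/2))$ are comparable to $|y|^{b-d-\alpha}(1+|y'|)^{-b}$, because $b<\min(\alpha,d-1)$. Integrating over $y\in A$ and scaling we get (RK) for the Lebesgue measure. By Corollary~\ref{c:S} the stable process satisfies (H).\qed

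Three questions remain open here. (1) We verified (O) only under (S) or translation invariance. For other singular kernels it stays in Theorem~\ref{t:H} as a separate necessary condition, and we have not decided whether (RK) implies it. (2) The proof of Theorem~\ref{t:m} uses the lower bound in (\ref{nu}). Without it, convexity in (\ref{C}) should presumably be replaced by convexity along the directions of the jumps. (3) Our constants are not uniform as $\alpha\to2$.

\end{document}
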